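\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hg}{Hg}

\begin{document}

\title{The index of degeneracy of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a simple abelian variety of dimension $g$ over $\C$ or $\overline{\F}_p$. We show that if some power of $A$ carries a Hodge or Tate class not generated by divisors, then so does $A^r$ for some $r\le(C\sqrt g)^{\sqrt g}$, and that this is optimal up to the absolute constant $C$. The same optimal bound holds for generators of the group of multiplicative relations among Frobenius eigenvalues, whatever the Newton polygon. This improves a theorem of Dupuy, Kedlaya and Zureick-Brown. For arbitrary abelian varieties the best bound, whose existence over finite fields is due to Zarhin, is shown to be $\exp(g^{1/2+o(1)})$.
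\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper determines how high a power of a simple abelian variety one may have to take before meeting a Hodge or Tate class that does not come from divisors. Let $A$ be an abelian variety of dimension $g$ over $\C$ (resp.\ $\overline{\F}_p$). A Hodge class (resp.\ a Tate class, that is, an element of $H^{2i}(A,\Q_l(i))$, $l\ne p$, fixed by a power of Frobenius) is \emph{exceptional} if it lies outside the algebra generated by divisor classes. The \emph{index of degeneracy} $\ind(A)$ is the least $r$ such that $A^r$ carries an exceptional class, and is $\infty$ if there is no such $r$. Elliptic curves have infinite index, and we assume $g\ge2$ throughout.

The problem goes back to Ribet, who asked whether a simple CM abelian variety of finite index must have index $1$ (see \cite{Gor}). Lenstra proved this when the CM field is abelian, White \cite{Whi} gave a counterexample of dimension $100$, and Yanai \cite{Yan} computed the index for a further class of CM abelian varieties. Over finite fields Zarhin \cite{Zar}, answering a question of Kedlaya, proved that a finite index is bounded in terms of $g$ alone. Dupuy, Kedlaya and Zureick-Brown \cite{DKZ} made his argument effective for simple varieties. As a function of $g$ their bound has size $g^{g+O(1)}$ for ordinary varieties, and is larger in general. We know of no earlier lower bound that grows with $g$. The correct size turns out to be about $g^{\sqrt g/2}$. Here and below $C$ denotes an effectively computable absolute constant.

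\begin{theorem}\label{thm:upper}
Let $A$ be a simple abelian variety of dimension $g$ with $\ind(A)<\infty$. Then $\ind(A)\le(4\sqrt g)^{\sqrt g}$ if the ground field is $\C$, and $\ind(A)\le(C\sqrt g)^{\sqrt g}$ if it is $\overline{\F}_p$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $g=4^k$ with $k\ge11$. There is a simple complex CM abelian variety $A$ of dimension $g$ such that
\[
(\sqrt g/65)^{\sqrt g}\le\ind(A)<\infty.
\]
For every prime $p$ there is a simple ordinary abelian variety of dimension $g$ over $\overline{\F}_p$ with the same property.
\end{theorem}

Thus, over each of these fields, and as $A$ ranges over the simple abelian varieties of finite index,
\[
\limsup_{g=\dim A\to\infty}\frac{\log\ind(A)}{\sqrt g\,\log g}=\frac12 .
\]

The theorem of \cite{DKZ} is phrased in terms of Frobenius eigenvalues, and we sharpen it in that form too. Let $A/\F_q$ have eigenvalues $\alpha_1,\dots,\alpha_{2g}$. A \emph{relation} is a vector $(k_i)\in\Z^{2g}$ such that $\prod\alpha_i^{k_i}$ is a root of unity times an integral power of $q$. Its \emph{weight} is $\sum|k_i|$. For $A$ absolutely simple, it is shown in \cite{DKZ} that the relations are generated by those of weight at most $g\,m^{2\delta}\delta^{\delta+1}$, where $m$ is the common denominator of the Newton slopes and $\delta\le g$ is the angle rank.

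\begin{theorem}\label{thm:relations}
For a simple abelian variety of dimension $g$ over a finite field, the group of relations is generated by relations of weight at most $(C\sqrt g)^{\sqrt g}$. For suitable models of the ordinary varieties of Theorem \ref{thm:lower}, every generating set contains a relation of weight at least $(\sqrt g/65)^{\sqrt g}$.
\end{theorem}

Simplicity can be dropped at a small cost.

\begin{theorem}\label{thm:general}
The upper bounds of Theorems \ref{thm:upper} and \ref{thm:relations} hold for all abelian varieties of dimension $g$ once they are replaced by $\exp\bigl(C\sqrt g\,(\log g)^{3/2}\bigr)$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item No CM hypothesis is made in the upper bounds, and no attempt has been made to optimize the constants.
\item Multiplying the examples by a power of a non-CM (resp.\ supersingular) elliptic curve does not change their index. Hence the largest finite index in dimension $g$ is $\exp(g^{1/2+o(1)})$. For non-simple varieties we do not close the remaining gap, a factor $O(\sqrt{\log g})$ in the exponent.
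\item Theorem \ref{thm:general} depends, through \cite{Mar}, on the classification of finite simple groups. The other theorems do not.
\end{itemize}
\end{remark}

A simpler form of our construction shows that every value of the index occurs. In particular, Ribet's question has a negative answer already in dimension $12$.

\begin{theorem}\label{thm:every}
For every $N\ge1$ and every odd prime $\ell\ge2N-1$ there is a simple complex CM abelian variety of dimension $4\ell$ and index exactly $N$.
\end{theorem}

All these statements concern the lattice $\Lambda$ of integer vectors orthogonal to the Galois conjugates of a vector of Hodge numbers or of slopes. The known way to control this system of equations is Hadamard's inequality, which Lombardo \cite[\S2.4]{Lom} applies to the matrix of the reflex norm, or Siegel's lemma, as in \cite{DKZ}. For a CM type it bounds the covolume of $\Lambda$ by $g^{g/2}$. We treat one irreducible Galois constituent $U$ of $\Lambda$ at a time. If $\dim U>\sqrt g$, the covolume is shared among at least $\dim U$ equal successive minima. If $\dim U\le\sqrt g$, we solve a much smaller system inside a lattice of $U$ itself.

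Section \ref{sec:prelim} collects the geometry of numbers that we need. Section \ref{sec:small} carries out the argument just sketched. Section \ref{sec:large} deals with the denominators of Newton slopes and with non-simple varieties, by finding short vectors in isotypic components. In Section \ref{sec:classes} we return to abelian varieties and deduce the upper bounds. The examples are built in Section \ref{sec:examples}.

\section{Preliminaries on Euclidean lattices}\label{sec:prelim}

A \emph{lattice} is a free abelian group $L$ of finite rank with an inner product on $L_\R$. We write $\vol L$ for its covolume in $L_\R$ and $L^*$ for its dual, so that $\vol L^*=1/\vol L$. Sublattices need not have full rank. If $L'\subset L$ is saturated, then $L/L'$ carries the quotient metric, $\vol L=\vol L'\cdot\vol(L/L')$, and $(L/L')^*$ is the annihilator of $L'$ in $L^*$. We let $\lambda(L)$ be the least $t$ such that the vectors of $L$ of length at most $t$ span $L_\Q$. For $L\subset\Z^n$ we define $\lambda_\infty(L)\le\lambda(L)$ in the same way using the sup norm. All implied constants are absolute.

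For $L$ of rank $r$ we use the following facts.
\begin{enumerate}
\item[(L1)] The successive minima satisfy $\lambda_1\cdots\lambda_r\le r^{r/2}\vol L$ (Minkowski).
\item[(L2)] A saturated $L\subset\Z^n$ contains independent vectors $z_1,\dots,z_r$ with $\prod\|z_i\|_\infty\le\vol L$ \cite{BV}.
\item[(L3)] $L^*$ contains a nonzero vector of length at most $r/\lambda(L)$ \cite{Ban}.
\item[(L4)] A sublattice of $L^*$ of rank $j$ has covolume at least $\lambda(L)^{-j}$.
\item[(L5)] A lattice $L\subset\Z^n$ is generated by vectors of sup norm at most $r\lambda_\infty(L)$.
\end{enumerate}
For (L4), pair a basis of the sublattice with $j$ short vectors of $L$ so as to get a nonzero integer determinant, and apply Hadamard's inequality. For (L5), reduce modulo $r$ independent short vectors.

\subsection{Lattices with an irreducible action}
For a finite group $K$ put $P_K=|K|^{-1}\sum_{\gamma\in K}\gamma$.

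\begin{lemma}\label{lem:fixed}
Let a finite group $G$ act isometrically on a lattice $L$ of rank $u$ and covolume $1$, with $L_\Q$ irreducible. Let $K$ be a subgroup of $G$.
\begin{enumerate}
\item Every sublattice of $L$ has covolume at least $1$.
\item $\vol L^K\le2^u$.
\item Every sublattice of $P_KL$ has covolume at least $2^{-u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1), the semistability of $L$, is well known (cf.\ \cite{CN}): the canonical filtration of \cite{Gra} is $G$-stable, hence trivial.

For (2), choose a chain $L=L_0\supset\dots\supset L_t=L^K$ with $L_{i+1}=L_i\cap\ker(\gamma_i-1)$ and $\gamma_i\in K$. The map $\gamma_i-1$ has norm at most $2$ and embeds $L_i/L_{i+1}$ in $L$. By (1), $\vol(L_i/L_{i+1})\ge2^{-\rk(L_i/L_{i+1})}$. Multiplying these inequalities gives (2).

For (3), let $L'=L\cap\ker P_K$. Its annihilator in $L^*$ is $(L^*)^K$, so $\vol L'=\vol(L^*)^K\le2^u$ by (2) for $L^*$. The preimage in $L$ of a sublattice $Y\subset P_KL$ has covolume $\vol Y\cdot\vol L'$, and this is at least $1$.
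\end{proof}

\subsection{Kernels with many endomorphisms}

\begin{lemma}\label{lem:siegel}
Let $B\ge1$, and let $\Gamma$ be a lattice with $\rk\Gamma\le B$ and $\lambda(\Gamma)\le B$. Let $T$ be a linear map of rank $k$ and norm at most $B$ from $\Gamma_\R$ to a Euclidean space, such that $T(\Gamma)$ is a lattice of rank $k$ and covolume at least $1/V$. Suppose that $J=\Gamma\cap\ker T$ is nonzero and admits endomorphisms of norm at most $B$ whose $\Q$-span is a unital algebra with no nonzero right module of dimension less than $j$. Then
\[
\lambda(J)\le B^{3+2k/j}\,V^{1/j}.
\]
\end{lemma}

\begin{proof}
By (L3) there is a nonzero $y\in J^*$ with $\|y\|\le B/\lambda(J)$. Its images under the transposes of the given endomorphisms span a space of dimension at least $j$. So $J^*$ has a sublattice $Y$ of rank $j$ with $\vol Y\le(B^2/\lambda(J))^j$. The preimage of $Y$ in $\Gamma^*$ has rank $j+k$ and covolume $\vol Y/\vol(\Gamma/J)$, which is at least $B^{-j-k}$ by (L4). As $\vol(\Gamma/J)\ge B^{-k}V^{-1}$, we get $(B^2/\lambda(J))^j\ge B^{-j-2k}V^{-1}$.
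\end{proof}

The next lemma extends Landau's bound for the order of a permutation, which is the case $k=1$.

\begin{lemma}\label{lem:landau}
Let $d_i$ be positive integers with $\sum d_i\le g$. If a subgroup $Q$ of $\bigoplus\Z/d_i\Z$ is generated by $k$ elements, then $\log|Q|\ll k+\sqrt{kg\log g}$.
\end{lemma}

\begin{proof}
Assume $k\ge1$. Split the ambient group into cyclic groups of prime power order. These orders have sum at most $g$. The order of $Q$ is at most the product, over the primes $p$, of the $k$ largest orders that are powers of $p$. Let $y\ge3$. At most $k\pi(y)\ll ky/\log y$ factors of this product are smaller than $y$, and a factor $x\ge y$ satisfies $\log x\le x(\log y)/y$. Hence $\log|Q|\ll ky+g(\log y)/y$. Take $y=3+\sqrt{(g\log g)/k}$.
\end{proof}

\section{Relation lattices and their small constituents}\label{sec:small}

\begin{definition}
A \emph{datum of size $g$} consists of the lattice $M=\Z^n$, with $1\le n\le g$ and orthonormal basis $e_1,\dots,e_n$; a group $G$ of signed permutation matrices containing $-1$; a subgroup $D\subset G$; and a vector $s\in P_DM$ with $\|s\|_1\le g$. Its \emph{relation lattice} is
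\[
\Lambda=\{z\in M:\langle z,\gamma s\rangle=0\text{ for all }\gamma\in G\}.
\]
The datum is \emph{integral} if $D=1$. It is \emph{transitive} if $G$ is transitive on the vectors $\pm e_i$, $n$ divides $g$, and $\|s\|_\infty\le g/n$.
\end{definition}

This section and the next prove the following.

\begin{theorem}\label{thm:lattice}
For a datum of size $g$, the quantity $\lambda_\infty(\Lambda)$ is at most
\begin{enumerate}
\item $(4\sqrt g)^{\sqrt g}$ if the datum is transitive and integral;
\item $(C\sqrt g)^{\sqrt g}$ if it is transitive;
\item $\exp(C\sqrt g\,(\log g)^{3/2})$ in all cases.
\end{enumerate}
\end{theorem}

\noindent\textbf{Notation.} A \emph{constituent} is an irreducible $\Q[G]$-module $U$ occurring in $M_\Q$. We put $\Delta=\End_G(U)$, $d=\dim_\Q\Delta$, $a=\dim_\Delta U$ and $u=\dim_\Q U=ad$. The isotypic component $M_U\subset M_\Q$ is isomorphic to $U^b$ for some $b$, and has dimension $\mu=abd\le g$. Distinct isotypic components are orthogonal. We write $P_U$ for the orthogonal projector onto $M_U$, and $\Lambda_U=\Lambda\cap M_U$. Since $\Lambda$ is $G$-stable,
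\begin{equation}\label{eq:max}
\lambda_\infty(\Lambda)\le\max_U\lambda_\infty(\Lambda_U).
\end{equation}

\subsection{A bound in terms of $\dim U$}

\begin{proposition}\label{prop:small}
Suppose that the datum is transitive. Put $\kappa=2$ if it is integral, and $\kappa=4$ otherwise. Then
\[
\lambda_\infty(\Lambda_U)\le\sqrt u\;\kappa^u\,e^{\sqrt g/e}\,g^{\sqrt g/2}.
\]
\end{proposition}

\begin{proof}
Assume $\Lambda_U\ne0$. Choose a $G$-stable lattice $L$ spanning $U$, with an invariant inner product for which $\vol L=1$. Let $H$ be the stabilizer of $e_1$, and write $e_i=\gamma_ie_1$. For $w\in U^H$ the rule $f_w(e_i)=\gamma_iw$ defines a $G$-map $M_\Q\to U$, and every $G$-map arises in this way. So $\dim U^H=bd$, which gives $b\le a$ and $b\le\sqrt g$. Consider the $\Delta$-linear map
\[
T:U^H\to U,\qquad T(w)=f_w(s).
\]
Let its rank over $\Q$ be $b_1d$. Then $W=L^H\cap\ker T$ has rank $b_0d$, where $b_0+b_1=b$.

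For $w\in W$ and $y\in L^*$, the vector
\begin{equation}\label{eq:vectors}
f_w^*(y)=\bigl(\langle y,\gamma_iw\rangle\bigr)_{1\le i\le n}
\end{equation}
lies in $\Lambda_U$, because $\langle f_w^*y,\gamma s\rangle=\langle y,\gamma T(w)\rangle=0$. Every irreducible submodule of $\Lambda_U\otimes\Q$ is the image of a $G$-map from the dual of $U$, and the transpose of that map kills $s$. Moreover $f_{\delta w}^*=f_w^*\delta^*$ for $\delta\in\Delta$. Hence the vectors \eqref{eq:vectors} span $\Lambda_U\otimes\Q$ as soon as the $y$ span $L^*_\Q$ and the $w$ span $W_\Q$ \emph{over $\Delta$}. By (L1) and irreducibility, we may take for the $y$ the orbit of a vector of length at most $\sqrt u$. It remains to find short $w$.

We first compute the Hilbert--Schmidt norm of $T$. Let $\chi$ be the trace on $U$, and let $w$ run through an orthonormal basis of $U^H_\R$. The $(i,j)$ entry of $\sum_wf_w^*f_w$ is
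\[
\sum_w\langle\gamma_jw,\gamma_iw\rangle=\chi(\gamma_jP_H\gamma_i^{-1}).
\]
On the other hand $P_U=\frac a{|G|}\sum_\gamma\chi(\gamma^{-1})\gamma$. Since $|G|=2n|H|$, and $\gamma e_j=\pm e_i$ exactly when $\gamma\in\pm\gamma_iH\gamma_j^{-1}$, the $(i,j)$ entry of $P_U$ is $\frac an\chi(\gamma_jP_H\gamma_i^{-1})$. Therefore
\[
\|T\|_{\rm HS}^2=\frac na\,\|P_Us\|^2\le\frac{g^2}a .
\]
By the inequality of the means, the product of the nonzero singular values of $T$ is at most $(g^2/ab_1d)^{b_1d/2}\le(g/b_1)^{b_1d}$. This is to be read as $1$ if $b_1=0$.

The lattice $T(L^H)$ lies in $P_DL$, so it has covolume at least $(2/\kappa)^u$ by Lemma \ref{lem:fixed}. The same lemma gives $\vol L^H\le2^u$. Hence
\[
\vol W=\frac{\vol L^H}{\vol(L^H/W)}\le\kappa^u(g/b_1)^{b_1d}.
\]
Let $\lambda_i$ be the successive minima of $W$. They are at least $1$, by Lemma \ref{lem:fixed}(1). Put $i=(b_0-1)d+1$. Any $i$ independent vectors span $W_\Q$ over $\Delta$, and (L1) gives $\lambda_i^d\le g^{b_0d/2}\vol W$. So
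\[
\lambda_i\le\kappa^u\,g^{b/2}\,(\sqrt g/b_1)^{b_1}\le\kappa^u\,g^{\sqrt g/2}\,e^{\sqrt g/e}.
\]
The coordinates of \eqref{eq:vectors} are at most $\|y\|\,\|w\|$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}(1)}
Assume $\Lambda\ne0$ and put $t=\lambda_\infty(\Lambda)$. The vectors of $\Lambda$ of sup norm less than $t$ span a proper $G$-stable subspace $N$ of $\Lambda_\Q$. Choose a constituent $U$ occurring in $\Lambda_\Q/N$.

Suppose $u\le\sqrt g$. As $\Lambda_U\not\subset N$, we have $t\le\lambda_\infty(\Lambda_U)$. Proposition \ref{prop:small} gives the result, since $\sqrt u\le e^{\sqrt g/(2e)}$ and $2e^{3/(2e)}<4$.

Suppose $u>\sqrt g$. At least $u$ of the vectors given by (L2) lie outside $N$, so $t^u\le\vol\Lambda=\vol(M\cap\Lambda^\perp)$. The space $\Lambda^\perp$ is spanned by the integer vectors $\gamma s$, of length at most $g/\sqrt n$. Write $m=g/n\in\Z$. Hadamard's inequality gives
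\[
t^u\le(g/\sqrt n)^n=(gm)^{n/2}\le g^{mn/2}=g^{g/2},
\]
and $t\le g^{\sqrt g/2}$. \qed

\section{Isotypic components, without the integrality assumption}\label{sec:large}

When $D\ne1$ the common denominator of $s$ can be as large as $\exp(\sqrt g)$, so that clearing it before applying Hadamard's inequality costs too much. We work instead in the ring $R=\End_G(M)$, which preserves $P_DM$ and is stable under transposition.

Along a $G$-orbit $O$ of pairs of indices, the entries of an element of $R$ agree up to prescribed signs, or are forced to vanish. So $R$ has a $\Z$-basis of matrices $r_O$, each with entries $\pm1$ on one orbit $O$ and $0$ elsewhere. They have Hilbert--Schmidt norm at most $g$. We put
\[
\lambda_U=\lambda(M\cap M_U),\qquad\rho=\min(a,b)\le\sqrt g.
\]

\begin{proposition}\label{prop:large}
If $\Lambda_U\ne0$, then $\log\lambda(\Lambda_U)\ll\rho\log(g\lambda_U)+\sqrt{g\log g}$.
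\end{proposition}

\begin{proof}
Let $\Gamma$ be the image of $R$ in $\End_G(M_U)\cong\Mat_b(\Delta)$, with the Hilbert--Schmidt norm. Put $T(r)=r(P_Us)$. Then $J=\Gamma\cap\ker T$ is a left ideal, and $J_\Q$ contains the orthogonal projector onto $\Lambda_U\otimes\Q$. We apply Lemma \ref{lem:siegel} with $B=g^2$ and $j=bd$, the endomorphisms being left multiplication by the $r_O$. The rank of $T$ satisfies $k\le\min(b^2d,abd)=\rho j\le j^2$.

Choose $r_1,\dots,r_k\in R$ such that the vectors $P_Ur_is$ form a basis of $T(\Gamma)$. The $r_is$ lie in $P_DM$. The group $P_DM/M^D$ is a sum of groups $\Z/d_i\Z$, where the $d_i$ are the lengths of certain $D$-orbits on the coordinate axes, so $\sum d_i\le g$. Let $Q$ be the subgroup generated by the $r_is$. A sublattice of index $|Q|$ in $T(\Gamma)$ then lies in $P_UM=(M\cap M_U)^*$. By (L4) we may take $V=|Q|\lambda_U^k$. Thus
\[
\lambda(J)\le g^{6+4\rho}\,\lambda_U^{\rho}\,|Q|^{1/j},
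\]
and $j^{-1}\log|Q|\ll\sqrt{g\log g}$ by Lemma \ref{lem:landau}.

For $r\in J$ and $v\in M\cap M_U$ we have $\langle r^tv,\gamma s\rangle=\langle v,\gamma T(r)\rangle=0$, so $r^tv\in\Lambda_U$. These vectors span $\Lambda_U\otimes\Q$, because $J_\Q$ contains the projector onto that space. Hence $\lambda(\Lambda_U)\le\lambda(J)\lambda_U$.
\end{proof}

\subsection{Short vectors in a large isotypic component}
To isolate $M_U$ we remove some of the other components with an element of the group ring, and the rest with an element of $R$.

\begin{proposition}\label{prop:isotypic}
$\lambda_U\le g^{5g/\mu}$.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be either $R$ or the image of $\Z[G]$ in $\End(M)$. For a set $S$ of constituents, let $\mathcal O_S$ be the image of $\mathcal O$ in $\End(\bigoplus_{U'\in S}M_{U'})$, with the inner product $\tr(xy^t)$. This form is integral, being the trace of an integer matrix on a stable rational subspace. Also $\mathcal O_S$ is generated by elements of length at most $g$. Therefore
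\[
1\le\vol\mathcal O_S\le g^{\rk\mathcal O_S}.
\]
Over $\Q$, the algebra $\mathcal O_S$ is the orthogonal sum of the $\mathcal O_{\{U'\}}$. So if $U\in S$, the kernel of $\mathcal O_S\to\mathcal O_{S\setminus\{U\}}$ has covolume at most $g^{\rk\mathcal O_S}$ and rank $\rk\mathcal O_{\{U\}}\le g^2$. By (L1), some element of $\mathcal O$ kills $M_{U'}$ for all $U'\in S\setminus\{U\}$, and acts on $M_U$ by a nonzero operator of norm at most
\begin{equation}\label{eq:killer}
g^{\,1+\rk\mathcal O_S/\rk\mathcal O_{\{U\}}}.
\end{equation}

The rank of $\mathcal O_{\{U\}}$ is $\alpha=a^2d$ for the group ring and $\beta=b^2d$ for $R$, and $\alpha\beta=\mu^2$. Denote by primes the corresponding numbers for $U'$. For each $U'$ we have $\alpha'/\alpha\le\mu'/\mu$ or $\beta'/\beta\le\mu'/\mu$. Let $S_1$ and $S_2$ be the sets defined by these two conditions; both contain $U$. Apply the above to the group ring with $S_1$, and to $R$ with $S_2$. Since $\sum\mu'\le g$, we obtain elements $x$ and $r$ for which \eqref{eq:killer} is at most $g^{1+g/\mu}$.

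The integer matrix $xr$ kills every $M_{U'}$ with $U'\ne U$. It is nonzero, because $rM_U$ contains a copy of $U$, and $x$ does not vanish on $U$. One of its columns is thus a nonzero vector $v\in M\cap M_U$ with $\|v\|\le g^{2+2g/\mu}$. The vectors $r_O\gamma v$ span $M_U$ and have length at most $g^{3+2g/\mu}\le g^{5g/\mu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}(2)]
We have $\rho u\le\mu\le g$. So Propositions \ref{prop:large} and \ref{prop:isotypic} give an absolute constant $c$ such that
\[
\log\lambda(\Lambda_U)\le c\,\frac gu\log g+c\sqrt{g\log g}.
\]
If $u\ge4c\sqrt g$, this is at most $\frac12\sqrt g\log g+c^2\sqrt g$, because $c\sqrt{\log g}\le\frac14\log g+c^2$. If $u<4c\sqrt g$, we use Proposition \ref{prop:small}. Now apply \eqref{eq:max}.
\end{proof}

\subsection{Short vectors in an arbitrary isotypic component}
This subsection serves only for non-simple varieties. We use two results on permutation groups.
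\begin{enumerate}
\item[(G1)] \cite[Theorem 1.1]{Mar} A primitive group of degree $\nu$ either has order $\exp(O(\log^2\nu))$, or lies between $\mathrm{Alt}_m^r$ and $\mathrm{Sym}_m\wr\mathrm{Sym}_r$ for some $m\ge2$ and $r\ge1$ with $m^r\le\nu$.
\item[(G2)] \cite[Theorem 5.2A]{DM} If $m\ge10$ and $1\le t\le m/2$, a subgroup of $\mathrm{Alt}_m$ of index less than $\frac12\binom mt$ contains the pointwise stabilizer of $t$ points.
\end{enumerate}
The \emph{subdegrees} of a transitive group are the orbit lengths of a point stabilizer.

\begin{lemma}\label{lem:subdegrees}
The least common multiple of the subdegrees of a transitive group of degree at most $g$ is $\exp(O(\log^2g))$.
\end{lemma}

\begin{proof}
Take a maximal chain $H_0<\dots<H_l$ from a point stabilizer to the whole group. Let $G_i$ be the primitive group induced on $H_i/H_{i-1}$, and $\nu_i$ its degree, so that $\prod\nu_i\le g$. Each subdegree has the form
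\[
[K:K\cap H_0]=\prod_i[K\cap H_i:K\cap H_{i-1}],
\]
with $K$ conjugate to $H_0$. The $i$-th factor is an orbit length of a subgroup of index at most $g$ in $G_i$. It therefore divides the index of a subgroup of index at most $g^2$ in $G_i$. Let $N_i$ be the least common multiple of all such indices. It suffices to prove that $\log N_i\ll\log g\,\log\nu_i$.

In the first case of (G1) this follows from $N_i\le|G_i|$. In the second case put $t=\lfloor2\log_2g\rfloor+5$. If $m\le2t$, then $\log|G_i|\le rm\log m+r\log r\ll\log g\,\log\nu_i$. If $m>2t$, then $g^2<2^{t-1}\le\frac12\binom mt$. By (G2), a subgroup of index at most $g^2$ in $G_i$ contains a copy of $\mathrm{Alt}_{m-t}$ in each of the $r$ factors. So $N_i$ divides $r!\,(2\cdot m!/(m-t)!)^r$, whose logarithm is $\ll r\log r+rt\log m\ll\log g\,\log\nu_i$.
\end{proof}

\begin{proposition}\label{prop:quasi}
$\log\lambda_U\ll\log^2g$.
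\end{proposition}

\begin{proof}
The lattice $M\cap M_U$ splits along the orbits of $G$ on the coordinate axes, so we may assume that there is one orbit. Write $P_U=\sum c_Or_O$. Then $c_O|O|=\tr(P_Ur_O^t)$ is the trace of $r_O^t$ on $M\cap M_U$, hence an integer. Each $|O|$ is $n$ times a subdegree. By Lemma \ref{lem:subdegrees}, $NP_U$ is an integer matrix for some positive integer $N=\exp(O(\log^2g))$. Its columns span $M_U$ and have length at most $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}(3)]
Since $\mu\ge\rho^2$, Propositions \ref{prop:isotypic} and \ref{prop:quasi} give
\[
\rho\log\lambda_U\ll\min\Bigl(\frac{g\log g}\rho,\ \rho\log^2g\Bigr)\le\sqrt g\,(\log g)^{3/2}.
\]
We conclude by Proposition \ref{prop:large} and \eqref{eq:max}.
\end{proof}

\section{Description of the exceptional classes}\label{sec:classes}

Let $X$ be a finite $\mathrm{Gal}(\overline\Q/\Q)$-set on which complex conjugation acts freely and centrally. Let $M_X$ be the lattice generated by vectors $e_x$, $x\in X$, subject to $e_{\bar x}=-e_x$, with one vector from each conjugate pair forming an orthonormal basis. The Galois group acts on $M_X$ through a group $G$ of signed permutations containing $-1$. We identify an odd function $s$ on $X$ with the vector such that $\langle s,e_x\rangle=s(x)$.

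\subsection{Complex abelian varieties}
Let $V=H^1(A,\Q)$. Let $X$ be the set of non-real homomorphisms from the centre of $\End(A)\otimes\Q$ to $\C$. For $x\in X$ let $V_x\subset V_\C$ be the eigenspace, and put
\[
s(x)=\dim V_x^{1,0}-\dim V_x^{0,1}.
\]
If $X\ne\emptyset$, this defines an integral datum of size $g$ on $M_X$, which is transitive when $A$ is simple. Let $\Lambda$ be its relation lattice.

The Hodge group $\Hg$ is the smallest $\Q$-subgroup of $\mathrm{GL}(V)$ containing the circle that defines the Hodge structure. It is connected and reductive, and its invariants in $H^*(A^r)$ are the Hodge classes. It lies in the Lefschetz group $S$, the centralizer of $\End(A)$ in the symplectic group of a polarization, and the two groups have the same commutant in $\End(V)$. We recall the following from \cite[\S2 and Theorem 3.2]{Mil}; see also \cite{Mur}.
\begin{itemize}
\item The invariants of $S$ in $H^*(A^r)$ form the algebra generated by divisors.
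\item $S_\C$ is a product of groups $\mathrm{Sp}(W)$, $\mathrm O(W)$ and $\mathrm{GL}(W)$, and $V_\C$ is a sum of copies of the spaces $W$ and their duals.
\item The factors $\mathrm{GL}(W)$ correspond to the pairs $\{x,\bar x\}\subset X$. The space $V_x$ is a multiple of $W$, and $V_{\bar x}$ is its dual.
\end{itemize}

\begin{proposition}\label{prop:hodge}
If $4<\ind(A)<\infty$, then $\Lambda\ne0$, and $\ind(A)\le\|z\|_\infty$ for every nonzero $z\in\Lambda$.
\end{proposition}

\begin{proof}
There is no factor $\mathrm O(W)$: as in \cite{Mur}, the line $\det W\subset H^*(A,\C)$ would be fixed by $\Hg$ but not by $S$. So $S$ is connected.

An $\Hg$-equivariant projector from $\End(V)$ onto $\operatorname{Lie}\Hg$ is a Hodge class in $V^{\otimes4}\subset H^4(A^4)$. It is fixed by $S$, so $\Hg$ is normal in $S$. Therefore $\Hg_\C$ either contains or centralizes each factor $\mathrm{Sp}(W)$ or $\mathrm{SL}(W)$ with $\dim W\ge2$. It cannot centralize one, because it acts irreducibly on $W$. Thus $\Hg$ contains the derived group of $S$. As $\ind(A)<\infty$, we have $\Hg\ne S$, and some nontrivial character of $S_\C$ is trivial on $\Hg$.

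The rule $e_x\mapsto\det V_x$ defines a Galois-equivariant embedding $z\mapsto\chi_z$ of $M_X$ into the torsion-free character group of $S_\C$, with finite cokernel. The character $\chi_z$ is trivial on $\Hg$ if and only if all its conjugates are trivial on the circle, that is, if and only if $z\in\Lambda$. Hence $\Lambda\ne0$.

Finally let $0\ne z\in\Lambda$ and $r=\|z\|_\infty$. Write $z=\sum_{x\in X}k_xe_x$ with $0\le k_x\le r$. The group $S$ acts on the line $\bigotimes_x\det(V_x^{\oplus k_x})\subset H^*(A^r,\C)$ by $\chi_z$. This line is fixed by $\Hg$ and not by $S$, so $A^r$ carries an exceptional class.
\end{proof}

With Theorem \ref{thm:lattice}, this proves Theorems \ref{thm:upper} and \ref{thm:general} over $\C$. For the examples we need an exact formula, which restates Pohlmann's theorem \cite{Poh}.

\begin{lemma}\label{lem:pohlmann}
If $A$ is simple of CM type $(E,\Phi)$, then $\ind(A)=\min\{\|z\|_\infty:0\ne z\in\Lambda\}$.
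\end{lemma}

\begin{proof}
Here $X=\Hom(E,\C)$, $s=\sum_{x\in\Phi}e_x$, and each $V_x$ is a line. Consider a monomial in an eigenbasis of $H^1(A^r,\C)$, having $k_x\le r$ factors of type $x$, and put $z=\sum k_xe_x$. The monomial is fixed by $\Hg$ if and only if $z\in\Lambda$, and by the torus $S$ if and only if $z=0$. The vectors $z$ that occur are those with $\|z\|_\infty\le r$.
\end{proof}

\subsection{Abelian varieties over finite fields}\label{sec:finite}
Let $X$ be the set of non-real Frobenius eigenvalues of $A/\F_q$, and $m(x)$ the multiplicity of $x$. We may assume $X\ne\emptyset$, since otherwise $A$ is supersingular, its index is infinite and its relations are generated in weight $2$. Let $v$ be a valuation of $\Q(X)$ with $v(q)=1$, and $D\subset G$ its decomposition group. Put
\[
s_0(x)=2v(x)-1,\qquad s(x)=m(x)s_0(x).
\]
These functions are odd and $D$-invariant. The length $|Dx|$ is the local degree of $\Q(x)$ at $v$, so $m(x)\,|Dx|\,v(x)\in\Z$ by Honda--Tate theory \cite{Tat2}. This shows that $s\in P_DM_X$. We obtain a datum of size $g$, which is transitive if $A$ is simple.

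Define $\Lambda_0$ like $\Lambda$, with $s_0$ in place of $s$. Multiplication by the function $m$ maps $\Lambda$ onto a subgroup of finite index in $\Lambda_0$, so
\begin{equation}\label{eq:Lambda0}
\lambda_\infty(\Lambda_0)\le g\,\lambda_\infty(\Lambda).
\end{equation}
The numbers $x/\sqrt q$ have absolute value $1$ at all places not above $p$. By Kronecker's theorem (cf.\ \cite[\S3.1]{DKZ}),
\begin{equation}\label{eq:kronecker}
\prod_{x\in X}(x/\sqrt q)^{k_x}\text{ is a root of unity}\iff\sum_{x\in X}k_xe_x\in\Lambda_0 .
\end{equation}

Map $\Z^{2g}$ onto $M_X$ by sending the $i$-th basis vector to $e_{\alpha_i}$, or to $0$ if $\alpha_i$ is real. The kernel is generated by vectors of weight at most $2$. By \eqref{eq:kronecker}, the relations are the vectors of even coordinate sum in the preimage of $\Lambda_0$. By (L5) they are generated in weight at most $2\max(2,g^2\lambda_\infty(\Lambda_0))$. Together with \eqref{eq:Lambda0} and Theorem \ref{thm:lattice}, this gives the upper bounds for relations in Theorems \ref{thm:relations} and \ref{thm:general}.

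Now let $A$ be given over $\overline\F_p$. Choose a model over $\F_q$ such that $\sqrt q$ and the eigenvalues generate a torsion-free group. Take a monomial in an eigenbasis of $H^1(A^r,\overline\Q_l)$, with $k_x$ factors of eigenvalue $x\in X$, and put $z=\sum k_xe_x$. By \eqref{eq:kronecker}, the Tate classes are spanned by the monomials of even degree with $z\in\Lambda_0$. Those of degree $2$ have $z=0$, by torsion-freeness, and they span the divisor classes by Tate's theorem \cite{Tat1}. So the algebra generated by divisors is spanned by the monomials of even degree with $z=0$. Hence $\ind(A)<\infty$ if and only if $\Lambda_0\ne0$, and in that case
\begin{equation}\label{eq:tateindex}
\frac1{\max m}\min_{0\ne z\in\Lambda_0}\|z\|_\infty\le\ind(A)\le2\min_{0\ne z\in\Lambda_0}\|z\|_\infty .
\end{equation}
For the upper bound one uses $2z$, which comes from a monomial of even degree. This completes the proofs of Theorems \ref{thm:upper} and \ref{thm:general}.

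\section{A family of varieties with large index}\label{sec:examples}

\subsection{CM types as matrices}\label{sec:matrices}
Let $u=2^k$. Let $\Q^u$ have a basis $(\delta_x)$ indexed by $\F_2^k$. For $a,b\in\F_2^k$ put
\[
X_a\delta_x=\delta_{x+a},\qquad Z_b\delta_x=(-1)^{b\cdot x}\delta_x .
\]
The matrices $\pm X_aZ_b$ form the extraspecial group $G_k$ of order $2u^2$. The group $G_1$ consists of the signed permutation matrices of size $2$, and the tensor product gives a surjection $G_1^k\to G_k$.

\begin{lemma}\label{lem:field}
For every prime $p$ there is a Galois CM field $E$ with group $G_k$, in which complex conjugation is $-1$ and $p$ splits completely.
\end{lemma}

\begin{proof}
The polynomial $\prod_{i\le k}(t^4-a_it^2+b_i)$ has Galois group $G_1^k$ when the $a_i,b_i$ are indeterminates. By Hilbert's irreducibility theorem with weak approximation \cite{Eke}, the rational specializations with the same group are dense in $\R^{2k}\times\Q_p^{2k}$. Take $(a_1,b_1)$ close to $(-5,4)$ in $\R^2$, the other pairs close to $(5,4)$ in $\R^2$, and all pairs close to $(5,4)$ in $\Q_p^2$. Then the polynomial splits over $\Q_p$, and complex conjugation is $(-1,1,\dots,1)$. Let $E$ be the subfield corresponding to the quotient $G_k$.
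\end{proof}

For this field $g=u^2$ and $X=G_k$, with the Galois action given by left multiplication. The map $e_\gamma\mapsto\gamma$ identifies $M_X\otimes\Q$ with $\Mat_u(\Q)$, with inner product $\tr(Y^tY')/u$. A CM type $\Phi$ is a choice of signs $\varepsilon(a,b)$, and its vector $s$ is the matrix
\[
T=\sum_{a,b}\varepsilon(a,b)X_aZ_b .
\]
Since $G_k$ spans $\Mat_u(\Q)$, we have
\begin{equation}\label{eq:matrixkernel}
\Lambda=\Bigl\{Y=\sum z_{a,b}X_aZ_b\ :\ z_{a,b}\in\Z,\ TY^t=0\Bigr\}.
\end{equation}
Recall also that $\Phi$ defines a simple abelian variety if and only if it is primitive, meaning that $\Phi\gamma=\Phi$ only for $\gamma=1$.

The $(x+a,x)$ entry of $T$ is the value at $x$ of the Fourier transform of $\varepsilon(a,\cdot)$, where $\hat h(x)=\sum_bh(b)(-1)^{b\cdot x}$. We shall make $T$ triangular, with entries $u$ below the diagonal and with a small diagonal that vanishes exactly once.

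\subsection{The diagonal}

\begin{lemma}\label{lem:boolean}
For $k\ge11$ there is a function $h:\F_2^k\to\{\pm1\}$ such that
\begin{equation}\label{eq:boolean}
\hat h(x)=0\iff x=0,\qquad\text{and}\qquad\prod_{x\ne0}|\hat h(x)|\le64^{2^k}.
\end{equation}
\end{lemma}

\begin{proof}
Call $h:\F_2^k\to\{0,\pm1\}$ \emph{good} if it satisfies \eqref{eq:boolean} and its zero set is a subspace of dimension $3$.

We first find a good function for $k=10$. The bent function $\beta(y,y')=(-1)^{y\cdot y'}$ on $\F_2^5\times\F_2^5$ has $\hat\beta=\pm32$ and $\hat\beta(0)=32$. Let $B_0$ be the span of the first three basis vectors. Let $B_1$ be a set of $12$ points outside $B_0$ on which $\beta=1$, containing the other seven basis vectors. Put $h=\beta-\mathbf 1_{B_0}-2\cdot\mathbf 1_{B_1}$. Then $\hat\beta(x)-\hat h(x)$ is a sum of $32$ signs, and these are all equal only if $x=0$. So $\hat h$ vanishes exactly at $0$ and $|\hat h|\le64$. Thus $h$ is good.

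Let $h$ be good on $\F_2^k$ with zero set $B$, and let $\eta$ be supported in $B$. On $\F_2^k\times\F_2$ put $h'(b,t)=h(b)+(-1)^t\eta(b)$. Then
\[
\widehat{h'}(x,0)=2\hat h(x),\qquad\widehat{h'}(x,1)=2\hat\eta(x).
\]
If $0<|\hat\eta|\le6$ everywhere, then $h'$ satisfies \eqref{eq:boolean}, because $2\cdot64\cdot12\le64^2$.

Let $\eta$ take the values $1,1,1,-1$ on the complement of a plane in $B$, and vanish elsewhere. Then $|\hat\eta|=2$ and $h'$ is good. So good functions exist for all $k\ge10$. If instead $\eta(0)=-1$ and $\eta=1$ on $B\setminus\{0\}$, then $|\hat\eta|\in\{2,6\}$ and $h'$ takes values in $\{\pm1\}$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Identify $\F_2^k$ additively with the field $\F_u$, and let $\theta$ generate $\F_u^\times$. The nonzero elements are the $a=(1+\theta)\theta^j$ with $0\le j\le u-2$. Put $x_a=\theta^j$ if $j\le u-3$, and $x_a=a$ if $j=u-2$. With $h$ as in Lemma \ref{lem:boolean}, define
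\[
\varepsilon(0,b)=h(b)(-1)^{b\cdot1},\qquad\varepsilon(a,b)=(-1)^{b\cdot x_a}\quad(a\ne0).
\]
The diagonal entries of $T$ are the numbers $\hat h(x+1)$. Each $a\ne0$ contributes a single entry, equal to $u$, in position $(x_a+a,x_a)$. These positions are $(\theta^{j+1},\theta^j)$ for $0\le j\le u-3$, and one position in the row indexed by $0$. In the order $1,\theta,\dots,\theta^{u-2},0$ the matrix $T$ is therefore lower triangular, and only its first diagonal entry vanishes. So $T$ has rank $u-1$, and $\Lambda\ne0$ by \eqref{eq:matrixkernel}.

If $\Phi\gamma=\Phi$, then $T(\gamma-1)=0$. So $\gamma-1$ has rank at most $1$, and $\tr\gamma\ge u-2$. The only element of $G_k$ with positive trace is $1$. Hence $\Phi$ is primitive.

Let $w$ be a nonzero integer vector in $\ker T$. Then $w(1)\ne0$, and
\[
u\,w(\theta^j)+\hat h(\theta^{j+1}+1)\,w(\theta^{j+1})=0\qquad(0\le j\le u-3).
\]
By \eqref{eq:boolean}, $|w(\theta^{u-2})|\ge u^{u-2}64^{-u}$. Every nonzero $Y=\sum z_{a,b}X_aZ_b$ in $\Lambda$ has such a vector as a row, and each entry of $Y$ is a signed sum of $u$ of the $z_{a,b}$. As $u\ge2^{11}$, we conclude that
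\begin{equation}\label{eq:lower}
\|z\|_\infty\ge u^{u-3}64^{-u}\ge(u/65)^u .
\end{equation}
Since $u=\sqrt g$, Lemma \ref{lem:pohlmann} proves the theorem over $\C$.

Now let $\mathfrak p$ be a prime of $E$ above the split prime $p$, and put $\mathfrak a=\prod_{\gamma\in\Phi}\gamma^{-1}\mathfrak p$. Choose $c\ge1$ such that $\mathfrak a^c=(\xi)$ is principal. Then $\pi=p^c\xi/\bar\xi$ generates $\mathfrak a^{2c}$ and is a Weil $q$-number for $q=p^{2c}$. Its conjugates have slopes $v_{\mathfrak p}(\gamma\pi)/v_{\mathfrak p}(q)=\mathbf 1_\Phi(\gamma)$. As $\Phi$ is primitive, every positive power of $\pi$ generates $E$. By Honda--Tate theory \cite{Tat2}, $\pi$ belongs to an absolutely simple ordinary abelian variety of dimension $g$. Over every finite extension of $\F_q$, this variety has $m=1$ and $s_0=T$ in the notation of \S\ref{sec:finite}. The theorem follows from \eqref{eq:tateindex} and \eqref{eq:lower}. \qed

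\smallskip
Any generating set for the relations of this variety contains an element with nonzero image in $\Lambda_0$. So \eqref{eq:lower} also gives the lower bound in Theorem \ref{thm:relations}.

\subsection{Proof of Theorem \ref{thm:every}}
Compose a field given by Lemma \ref{lem:field} for $k=1$ with a cyclic field of degree $\ell$, which is totally real. The result is a CM field of degree $8\ell$ with group $G_1\times\Z/\ell\Z$. Write $X,Z$ for $X_1,Z_1$, and let $\zeta$ be a primitive $\ell$-th root of unity. The space spanned by the $e_\gamma$ is now
\[
\Mat_2(\Q)\otimes\Q[\Z/\ell\Z]=\Mat_2(\Q)\times\Mat_2(\Q(\zeta)),
\]
and the two factors are orthogonal. A CM type consists of four functions $\varepsilon_0,\dots,\varepsilon_3:\Z/\ell\Z\to\{\pm1\}$, the coefficients of $1,Z,X,XZ$. Choose $\varepsilon_1=\varepsilon_3$ with sum $2N-1$. Choose $\varepsilon_0$ with sum $-1$, and put $\varepsilon_2(t)=\varepsilon_0(t-1)$.

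Put $\sigma_i=\sum_t\varepsilon_i(t)\zeta^t$. The second component of $s$ has determinant
\[
\sigma_0^2-\sigma_1^2-\sigma_2^2+\sigma_3^2=(1-\zeta^2)\sigma_0^2,
\]
which is nonzero because $\varepsilon_0$ is not constant. The Galois group embeds in $\mathrm{GL}_2(\Q(\zeta))$, so the type is primitive. It also follows that the elements of $\Lambda$ are constant along $\Z/\ell\Z$. We may thus identify $\Lambda$, with its sup norm, with the lattice \eqref{eq:matrixkernel} for the first component
\[
T=2\begin{pmatrix}N-1&-N\\N-1&-N\end{pmatrix}.
\]
Its elements are the matrices
\[
\begin{pmatrix}z_0+z_1&z_2-z_3\\z_2+z_3&z_0-z_1\end{pmatrix}
=\begin{pmatrix}iN&i(N-1)\\jN&j(N-1)\end{pmatrix},\qquad i,j\in\Z,
\]
with integral $z_0,\dots,z_3$. Integrality holds exactly when $i$ and $j$ are both even. Finally,
\[
\|z\|_\infty=\tfrac12\max\bigl(|i|N+|j|(N-1),\ |i|(N-1)+|j|N\bigr),
\]
whose least nonzero value is $N$. By Lemma \ref{lem:pohlmann} the index is $N$. \qed

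\end{document}
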